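\documentclass[prl,amsmath,amssymb,onecolumn,notitlepage,10pt]{revtex4-1}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{Variance and Gaussian phase of stochastic growth in time dependent environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-dimensional Kardar-Parisi-Zhang (KPZ) equation with droplet initial condition, noise variance $c(t)$ and no external potential. For every profile with $|tc'|+|t^2c''|\le Kc$, we prove that the variance of the height is comparable at all times to $\int_0^t(u^{1/2}+u^{2/3})\,ds/s$, where $u(s)=s\,c(s)^2$. Fluctuations saturate if and only if $\int^\infty c(t)\,t^{-1/2}dt$ is finite. This differs from the condition $\int^\infty c^2<\infty$ found by Barraquand, Le Doussal and Rosso in a tuned potential. When fluctuations do not saturate, we give a necessary and sufficient condition for a Gaussian limit. For $c(t)\propto t^{-\alpha}$ we establish the predicted growth and wandering exponents when $\alpha<1/2$, and a central limit theorem with variance $\sigma^2\log t$ when $\alpha=1/2$.
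\end{abstract}

\maketitle

{\bf Introduction.} The subject of this paper is the KPZ equation \cite{KPZ} with a noise whose strength varies in time,
\be\label{kpz}
\partial_t h=\partial_x^2h+(\partial_xh)^2+\sqrt{2c(t)}\,\xi(x,t),
\ee
where $\xi$ is a unit space-time white noise. We use the Cole-Hopf solution with droplet initial condition. Thus $h=\log Z$, where $\partial_tZ=\partial_x^2Z+\sqrt{2c(t)}\,\xi Z$ in the It\^o sense and $Z(x,0)=\delta(x)$. The field $Z$ is the partition function of a continuum directed polymer. For constant $c$ the height fluctuates on the scale $(c^2t)^{1/3}$ with the GUE Tracy-Widom (TW) law \cite{ACQ,TWphys}, and the full scaling limit is known \cite{Wu}. For varying $c$, equation \eqref{kpz} has no known exact solution, except when $1/c$ is affine.

Following a zero temperature result of Johansson \cite{Joh}, Barraquand, Le Doussal and Rosso \cite{BLR} observed that solvability is restored if one adds the potential $-\frac14c\,(1/c)''x^2$ to \eqref{kpz}. A change of variables then gives the standard KPZ equation at time $\tau(t)=\int_0^tc^2$. In that model the fluctuations are TW if $\tau(\infty)=\infty$, and they saturate otherwise. For $c\propto t^{-\alpha}$ with $\alpha<1/2$, the growth and wandering exponents are
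\be\label{exponents}
\beta(\alpha)=\frac{1-2\alpha}{3},\qquad \zeta(\alpha)=\frac{2-\alpha}{3}.
\ee
For \eqref{kpz} itself, they surmised that the exponents are unchanged, although the law may change. They argued heuristically that the fluctuations are Gaussian at $\alpha=1/2$. They also suggested that the criterion based on $\tau(\infty)$ holds beyond the solvable cases \cite[Suppl.\ II 6)]{BLR}. We know of no later proof or disproof of these predictions.

Here we treat \eqref{kpz} rigorously, without any potential, for all profiles which are smooth on a logarithmic time scale. There are three sets of results.

(i) We determine the variance of the height up to constants, uniformly in the time and in the profile, and we prove \eqref{exponents}.

(ii) We find the exact criterion for saturation and the exact criterion for a Gaussian limit. A Gaussian phase lies between the saturated and the KPZ-like behaviors. It contains profiles with $\tau(\infty)<\infty$ as well as profiles with $\tau(\infty)=\infty$. Hence, for \eqref{kpz}, the criterion based on $\tau(\infty)$ fails in both directions.

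(iii) When $t\,c(t)^2$ has a finite limit and the fluctuations do not saturate, we obtain an asymptotic equivalent of the variance.

\bigskip
{\bf Inhomogeneous KPZ equation.} Let $\mathcal C_K$ be the class of positive $C^2$ functions on $[0,\infty)$ such that
\be\label{class}
|t\,c'(t)|+|t^2c''(t)|\le K\,c(t)\qquad\text{for all }t\ge0.
\ee
Neither monotonicity nor a power law is assumed. The profiles $(1+t/t_0)^{-\alpha}$ of \cite{BLR} belong to $\mathcal C_K$ with $K$ independent of $t_0$. Define
\be\label{defs}
u(t)=t\,c(t)^2,\qquad v(t)=\int_0^t\big(u(s)^{1/2}+u(s)^{2/3}\big)\frac{ds}{s},\qquad M(t)=1+\max_{s\le t}u(s)^{1/3}.
\ee
The number $u(s)$ is the dimensionless strength of the noise at times of order $s$. Let $p_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$. By Galilean invariance the law of $h(x,t)-\log p_t(x)$ does not depend on $x$, so we take $x=0$. We write $\langle\cdot\rangle$ for the thermal average over the polymer path $X$ from $(0,0)$ to $(0,t)$.

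Constants $C$ depend only on $K$ and on their subscripts. The symbol $\asymp$ means that the ratio lies in $[1/C,C]$, and $\simeq$ means that it tends to $1$.

\begin{theorem}\label{thm:var}
For all $c\in\mathcal C_K$, $t>0$ and $p\ge2$,
\begin{gather}
\Var h(0,t)\asymp v(t),\qquad \|h(0,t)-\E h(0,t)\|_p\le C_p\,v(t)^{1/2},\label{var}\\
\Big|\E h(0,t)-\log p_t(0)+\frac{\tau(t)}{12}\Big|\le C\int_0^t\min\big(u(s)^{1/2},u(s)^{1/3}\big)\frac{ds}{s}.\label{mean}
\end{gather}
Moreover $\E\langle\max_{s\le t}X_s^2\rangle\le C\,tM(t)$. There is $U=U(K)$ such that $\E\langle\max_{s\le t}X_s^2\rangle\asymp tM(t)$ whenever $u(t)=\max_{s\le t}u(s)\ge U$.
\end{theorem}

Each time scale thus adds its own variance. The contribution is of Edwards-Wilkinson type, $u^{1/2}$, where the noise is weak, and of KPZ type, $u^{2/3}$, where it is strong. For $c=(1+t)^{-\alpha}$ with $\alpha<1/2$, the variance is of order $t^{2\beta(\alpha)}$ and the squared wandering is of order $t^{2\zeta(\alpha)}$, as predicted.

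\bigskip
{\bf The three phases.} Let $\chi_t$ be $h(0,t)$, centered and normalized to unit variance. Let $\mathcal N$ be a standard Gaussian and $d_W$ the Wasserstein-1 distance.

\begin{theorem}\label{thm:phases}
(a) Let $c\in\mathcal C_K$. If $\int^\infty c(s)s^{-1/2}ds<\infty$, then $h(0,t)-\log p_t(0)$ converges in every $L^p$, $p<\infty$, to the finite, non-constant variable $\log\lim_{s\to\infty}\int Z(x,s)\,dx$. Otherwise $v(t)\to\infty$, and no deterministic centering makes $h(0,t)$ tight.

(b) For all $c\in\mathcal C_K$ and $t>0$,
\be\label{BE}
d_W(\chi_t,\mathcal N)\le C\,\big(M(t)^2/v(t)\big)^{1/4}.
\ee

(c) Along any sequence of profiles in $\mathcal C_K$ and of times for which $v\to\infty$, the variable $\chi_t$ converges in law to $\mathcal N$ if and only if $M^2/v\to0$.
\end{theorem}

The condition in (c) says that no single time scale carries a positive fraction of the variance.

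\begin{theorem}\label{thm:amp}
Let $c\in\mathcal C_K$, and suppose that $u(t)\to\lambda\in[0,\infty)$ and $v(t)\to\infty$.

(a) If $\lambda=0$, then $\Var h(0,t)\simeq(2\pi)^{-1/2}\int_0^tc(s)s^{-1/2}ds$.

(b) If $\lambda>0$, then $\Var h(0,t)\simeq\sigma^2(\lambda)\log t$. The amplitude depends only on $\lambda$, and it is comparable to $\lambda^{1/2}+\lambda^{2/3}$ with absolute constants.
\end{theorem}

The family $c(t)=(1+t)^{-\alpha}(\log(e+t))^{-\kappa}$ displays all the regimes as $t\to\infty$:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l@{\qquad}l@{\qquad}l}
\hline
Parameters & $\Var h(0,t)$ & Behavior of $\chi_t$\\
\hline
$\alpha<1/2$ & of order $t^{2(1-2\alpha)/3}(\log t)^{-4\kappa/3}$ & no Gaussian limit point\\
$\alpha=1/2$, $\kappa<0$ & of order $(\log t)^{1-4\kappa/3}$ & Gaussian limit\\
$\alpha=1/2$, $\kappa=0$ & $\simeq\sigma^2(1)\log t$ & Gaussian limit\\
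$\alpha=1/2$, $0<\kappa<1$ & $\simeq(\log t)^{1-\kappa}/\big((1-\kappa)\sqrt{2\pi}\big)$ & Gaussian limit\\
$\alpha=1/2$, $\kappa=1$ & $\simeq\log\log t/\sqrt{2\pi}$ & Gaussian limit\\
$\alpha=1/2$, $\kappa>1$, or $\alpha>1/2$ & bounded & saturation\\
\hline
\end{tabular}
\end{center}
For $\alpha=1/2$ and $1/2<\kappa\le1$ the fluctuations diverge although $\tau(\infty)<\infty$. For $\alpha=1/2$ and $\kappa\le1/2$ they are not TW although $\tau(\infty)=\infty$.

The TW law also fails for some pure powers below the transition. For $\kappa=0$ and $0\le\alpha<1/2$ one may take $K=2$, and $M^2/v\to\frac23(1-2\alpha)$. By \eqref{BE}, every limit point of $\chi_t$ is within $C(1-2\alpha)^{1/4}$ of $\mathcal N$. So none of them is the standardized TW law when $\alpha$ is close enough to $1/2$.

\bigskip
{\bf Harmonic potential.} The profile $c=(1+t/t_0)^{-1/2}$ is mapped in \cite{BLR} to the KPZ equation with unit noise in the static potential $-Ay^2/2$. Here $A=1/(8t_0^2)$, and the new time is $\tau=t_0\log(1+t/t_0)$. The heights at the origin differ by a deterministic constant, see \eqref{change} below. Theorems \ref{thm:var} and \ref{thm:phases} therefore apply to a polymer in a harmonic well. Uniformly in $A\le1/8$ and $\tau\ge1$, its free energy has variance of order
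\be
\tau^{2/3}+A^{1/6}\tau .
\ee
As $\tau\to\infty$, with $A$ allowed to vary, it is asymptotically Gaussian if and only if $\tau\sqrt A\to\infty$.

\bigskip
{\bf Method and related work.} We divide time into blocks of geometrically growing length and switch the noise on block by block. Inside one block, the change of variables of \cite{BLR} compares \eqref{kpz} with the standard equation. The effect of a block is then bounded in terms of the position of the polymer. Conversely, the statistical tilt symmetry \cite{STS} bounds the position in terms of the effects of the blocks. These two bounds form a closed system of inequalities, in the spirit of the proof of the KPZ exponent relation in \cite{Cha}. The only integrable inputs are one-point results for constant $c$ \cite{ACQ,CG1,CG2}.

Gaussian fluctuations are known for the KPZ equation on a torus \cite{GK}, and the dependence of the variance on the size of the torus is studied in \cite{DGK}. Those works use compactness or the invariant measure, and neither is available here. The idea of proving a central limit theorem by cutting a path into nearly additive pieces comes from percolation in thin strips \cite{CD,DJP}. A decoupling of time scales is also used in \cite{CoDo} to rederive the log-normal limit \cite{CSZ} of two-dimensional polymers, which resembles our regime $u\to0$. Producing a large free energy by chaining favorable short segments is a known device in last passage percolation \cite{GH}. All proofs are in the Supplementary Material.

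\bigskip
{\bf Outlook:} For $\alpha<1/2$ we obtain the scale of the fluctuations, but we do not prove that $\chi_t$ converges. We have no closed formula for $\sigma^2(\lambda)$. Flat initial data are not covered, nor are lattice models, which lack the exact tilt symmetry.

\newpage
\begin{center}
{\large SUPPLEMENTARY MATERIAL}
\end{center}

Sections I and II contain estimates on a single time interval. Section III combines the time scales, and Section IV proves the three theorems.

\section{I Preliminaries}

We use the norm $\|Y\|_*=\inf\{r>0:\E e^{|Y|/r}\le2\}$, and we write $Y=O_*(r)$ if $\|Y\|_*\le Cr$. Recall that $\|Y\|_p\le C_p\|Y\|_*$. If $\|Y_n\|_*\le D$ for all $n\in\mathbb Z^d$, with $d\le2$, then for $\varepsilon>0$
\be\label{max}
\Big\|\sup_n\big(Y_n-\varepsilon D|n|^2\big)_+\Big\|_*\le C_\varepsilon D .
\ee
Indeed, $\E\exp\big(D^{-1}\sup_n(Y_n-\varepsilon D|n|^2)_+\big)\le1+2\sum_ne^{-\varepsilon|n|^2}$.

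\subsection{1) The polymer measure}

In this subsection $c\ge0$ is only bounded and measurable. Let $J=[a,b]$. Let $\mathsf P$ be the law of the Brownian bridge with transition kernel $p$ from $(x,a)$ to $(y,b)$, and $\mathsf E$ its expectation. The polymer weight, divided by $p_{b-a}(y-x)$, is a finite random measure $\mathsf W$ on continuous paths. For $F\in L^2(\mathsf P)$,
\be\label{chaos}
\mathsf W[F]=\mathsf EF+\sum_{n\ge1}\int_{a<s_1<\dots<s_n<b}\int_{\mathbb R^n}q^F_{s_1,\dots,s_n}(x_1,\dots,x_n)\prod_{i=1}^n\sqrt{2c(s_i)}\,\xi(dx_i\,ds_i),
\ee
where $q^F_{s_1,\dots,s_n}$ is the density of $(X_{s_1},\dots,X_{s_n})$ under $F\cdot\mathsf P$.

For constant $c=\bar c$ this is the continuum random polymer of \cite{AKQ,AJRS}. Formula \eqref{chaos} is the usual chaos expansion when $F$ depends on finitely many times. It extends to $L^2(\mathsf P)$ because the second moment of the right side is $\mathsf E^{\otimes2}[F(X)F(X')e^{2\bar c\mathcal L}]\le\text{const}\cdot\mathsf EF^2$, where $\mathcal L$ is the occupation density of $X-X'$ at $0$. For $c\le\bar c$, write the noise of the constant model as $\sqrt{2c}\,\xi+\sqrt{2(\bar c-c)}\,\xi'$ with $\xi'$ independent, and average its measure over $\xi'$.

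We set $W_J(x,y)=\mathsf W[1]$ and $\langle F\rangle=\mathsf W[F]/\mathsf W[1]$, and we use jointly measurable versions. The following standard properties follow from this construction.
\begin{itemize}
\item[(P1)] If $F$ vanishes on the paths which meet a space-time region, then $\mathsf W[F]$ does not depend on the noise in that region.
\item[(P2)] For each $(x_0,y_0)$, the field $W_J(\cdot+x_0,\cdot+y_0)$ has the law of $W_J$.
\item[(P3)] If $c\le\bar c$, then $\E W_J^{-p}$ is at most its value for the constant profile $\bar c$.
\item[(P4)] Consider a polymer on a longer interval, with no noise during $J$. Switching on the noise during $J$ multiplies the weight of the path outside $J$ by $W_J(X_a,X_b)$. In particular, it adds $\log\int W_J\,d\pi$ to the logarithm of the partition function. Here $\pi$ is the previous polymer law of $(X_a,X_b)$, which is independent of $W_J$.
\end{itemize}

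\subsection{2) Known results for the standard KPZ equation}

Let $\hat W_\tau$ denote $W_{[0,\tau]}(0,0)$ for $c\equiv1$, and let $\Upsilon_\tau=\tau^{-1/3}\big(\log(p_\tau(0)\hat W_\tau)+\tau/12\big)$. We use two facts:
\be\label{input}
\lim_{\tau\to\infty}\PP(\Upsilon_\tau\le s)=F_{\rm GUE}(s),\qquad\qquad
\PP(|\Upsilon_\tau|\ge s)\le Ce^{-s^{3/2}/C}\quad(\tau\ge1,\ s\ge0).
\ee
The first is proved in \cite{ACQ}. The second follows from \cite[Theorem 1.1]{CG1} and \cite[Theorem 1.11]{CG2}, and it shows that $\hat W_\tau$ has all negative moments. By scaling and (P3), for $\tau\ge1$,
\be\label{neg}
\E W_J(x,y)^{-p}\le\E\hat W_\tau^{-p}<\infty\qquad\text{if }|J|\sup_Jc^2\le\tau .
\ee
Since $\E W_J=1$, this bounds $\|\log W_J\|_*$ by a function of $\tau$. Together with \eqref{input}, it gives
\be\label{hom}
\log\hat W_\tau+\tau/12=O_*(1+\tau^{1/3})\qquad\text{for all }\tau>0 .
\ee

\subsection{3) Weak noise}

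\begin{lemma}\label{lem:weak}
Suppose that $\omega:=|J|\sup_Jc^2\le4$. Let $\pi$ be a random probability measure on $\mathbb R^2$, independent of the noise during $J$. Put $\bar W=\int W_J\,d\pi$ and $\Phi(\pi)=\int W^{(1)}_Jd\pi$, where $W_J^{(1)}$ is the term $n=1$ of \eqref{chaos} for $F=1$. Then
\be
\log\bar W=O_*(1),\qquad\|W_J^{(1)}(x,y)\|_p+\|W_J(x,y)-1\|_p\le C_p\,\omega^{1/4},\qquad\|\log\bar W-\Phi(\pi)\|_p\le C_p\,\omega^{1/2}.
\ee
\end{lemma}

\begin{proof}
By a Dirichlet integral, the $n$-th term of $W_J(x,y)$ has second moment at most $\sqrt\pi\,(\omega/2)^{n/2}/\Gamma(\frac{n+1}2)$. Hypercontractivity gives the second claim, and it bounds the sum of the terms $n\ge2$ by $C_p\omega^{1/2}$ in $L^p$. By convexity, these bounds and \eqref{neg} pass to $\bar W$. Finally, use $e^{|\log z|}\le z+1/z$ and $0\le z-1-\log z\le(z-1)^2/z$.
\end{proof}

\section{II Tilt symmetry and change of variables}

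\subsection{1) Statistical tilt symmetry}

\begin{lemma}\label{lem:tilt}
Consider a polymer on $J$ with bounded measurable $c$, and let $W=\mathsf W[1]$. Let $I\subset J$ be an interval, and let $X^\circ$ be the path on $I$ minus its chord over $I$. Suppose that $\|\log W-B\|_*\le D$, where $B$ is a function of the noise at times outside $I$. Then, for every continuous linear functional $g$ of $X^\circ$ with $\mathsf Eg^2=1$,
\be\label{tilt}
0\le\tfrac14\langle g^2\rangle\le\log\langle e^{g^2/4}\rangle=O_*(1+D).
\ee
Moreover $\E\langle\max_I|X^\circ|^2\rangle\le C|I|(1+D)$.
\end{lemma}

\begin{proof}
The function $f(s)=\mathsf E[gX_s]$ vanishes outside $I$. Under $e^{\theta g-\theta^2/2}\,\mathsf P$ the path is shifted by $\theta f$. By \eqref{chaos}, $\mathsf W[e^{\theta g-\theta^2/2}]$ therefore equals $W$ evaluated in the white noise $\xi(x+\theta f(s),s)$. This shift does not affect $B$. Hence
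\be
\log\langle e^{\theta g}\rangle=\theta^2/2+Y_\theta,\qquad\|Y_\theta\|_*\le2D .
\ee
Let $r^2=1+D$. Since $g^2/4=\theta g-\theta^2+(\theta-g/2)^2$, we have $e^{g^2/4}\le e^{r^2/4}\sum_{\theta\in r\mathbb Z}e^{\theta g-\theta^2}$. It follows that
\be
\langle e^{g^2/4}\rangle\le e^{r^2/4}\Big(\sum_ne^{-n^2/4}\Big)\exp\Big(\sup_n\big(Y_{nr}-n^2r^2/4\big)_+\Big).
\ee
Now \eqref{max} and Jensen's inequality give \eqref{tilt}.

By concavity of $z\mapsto\log^2(e+z)$, we also get $\E\langle g^4\rangle\le C(1+D)^2$. For increments of the path this reads $\E\langle|X^\circ_s-X^\circ_{s'}|^4\rangle\le C(1+D)^2|s-s'|^2$. Kolmogorov's criterion, under the measure $\E\langle\cdot\rangle$, yields the last claim.
\end{proof}

\subsection{2) Change of variables on a short interval}

From now on $c\in\mathcal C_K$. For a set of times $S$, put $\tau(S)=\int_Sc^2$. Fix $\delta_0\in(0,1]$ with $(1+\delta_0)^{4K}\le2$ and $(2K^2+K)\delta_0^2\le1$. We call $J=[a,(1+\delta)a]$ \emph{short} if $a>0$ and $\delta\le\delta_0$. On a short interval, $(\max c/\min c)^4\le2$.

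\begin{lemma}\label{lem:short}
Let $J$ be short, $\tau=\tau(J)$ and $x,y\in\mathbb R$. There is a coupling in which
\be
\log W_J(x,y)=\log\hat W_\tau+O_*\big(\delta^2(1+\tau^{1/3})\big).
\ee
In particular, $\log W_J(x,y)+\tau/12=O_*(1+\tau^{1/3})$.
\end{lemma}

\begin{proof}
By (P2) we may take $x=y=0$. Following \cite{BLR}, let $L=1/c$, use the new time $r=\int_a^sc^2$, and set $Y_r=c(s)X_s$. For smooth paths vanishing at both ends, an integration by parts gives
\be
\frac14\int_J(\partial_sX)^2ds=\frac14\int_0^\tau(\partial_rY)^2dr+\mathcal U,\qquad\mathcal U=\frac12\int_0^\tau A\,Y_r^2\,dr,\qquad A=-\tfrac12L^3L'' .
\ee
So the law of the Gaussian process $Y$ is that of a bridge on $[0,\tau]$, reweighted by $e^{-\mathcal U}$. In the new coordinates, $c^{3/2}\xi(dx\,ds)$ is a unit white noise. Term by term in \eqref{chaos}, we obtain
\be\label{change}
W_J(0,0)=\hat W_\tau\,\frac{\langle e^{-\mathcal U}\rangle}{\mathsf Ee^{-\mathcal U}},
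\ee
where the right side refers to the model $c\equiv1$. This holds whenever $e^{-\mathcal U}\in L^2(\mathsf P)$. In particular, it holds on any interval on which $A\ge0$.

By \eqref{class}, $|A|\tau^2\le\eta:=(2K^2+K)\delta^2\le1$. Let $g_i$ be the sine coefficients of $Y$, normalized to be independent standard Gaussians under $\mathsf P$. Parseval's identity reads $\int Y^2=\frac{\tau^2}3\sum_{i\ge1}a_ig_i^2$, where $a_i=6/(\pi i)^2$ and $\sum a_i=1$. Thus $|\mathcal U|\le\eta\sum a_ig_i^2/4$, which implies $e^{|\mathcal U|}\in L^2(\mathsf P)$. By the inequalities of Jensen and H\"older,
\be
\big|\log\langle e^{-\mathcal U}\rangle\big|\le\log\langle e^{|\mathcal U|}\rangle\le\eta\sum_ia_i\log\langle e^{g_i^2/4}\rangle .
\ee
This is $O_*(\eta(1+\tau^{1/3}))$, by \eqref{hom} and Lemma \ref{lem:tilt} with $B=-\tau/12$. In the same way $|\log\mathsf Ee^{-\mathcal U}|\le\eta$.
\end{proof}

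Combining (P4), Jensen's inequality and Lemma \ref{lem:short}, we get a lower bound on the effect of switching on the noise in a short interval $J$:
\be\label{jensen}
\log\int W_J\,d\pi\ \ge\ \int\log W_J\,d\pi=-\frac{\tau(J)}{12}+O_*\big(1+\tau(J)^{1/3}\big).
\ee

\section{III Decomposition into time scales}

Fix the final time $t$, and let $\rho=1+\delta_0/4$. For $k\ge0$ define
\be
t_k=t\rho^{-k},\quad I_k=[t_{k+1},t_k],\quad u_k=u(t_k),\quad m_k=1+u_k^{1/3},\quad w_k=\sqrt{t_km_k},\quad\mu_k=\sum_{j\ge0}\rho^{-|j-k|/4}m_j .
\ee
We call $I_k$ a block. The concentric interval $I_k^+$ of length $3|I_k|$ is short. On $I_k^+$ we have $u\asymp u_k$. Hence
\be
v(t)\asymp\sum_kv_k,\quad\text{where }v_k=u_k^{1/2}+u_k^{2/3},\qquad\text{and}\qquad M(t)\asymp\max_km_k\asymp\sup_k\mu_k .
\ee
Note also that $u_k\to0$ as $k\to\infty$, and that $\mu_j\le\rho^{|j-k|/4}\mu_k$.

A set $S\subset[0,t]$ is \emph{admissible} if each $S\cap I_k$ is an interval, possibly empty. Endpoints are ignored. Let $H_S$ and $\langle\cdot\rangle_S$ denote $\log W_{[0,t]}(0,0)$ and the thermal average for the profile $c\mathbf 1_S$. The quantity of interest is $H=H_{[0,t]}=h(0,t)-\log p_t(0)$. We write $H^{(k)}=H_{[0,t]\setminus I_k}$. With suprema over admissible $S$, put
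\be
D_k=\sup_S\Big\|H_S-H_{S\setminus I_k}+\frac{\tau(S\cap I_k)}{12}\Big\|_*,\qquad R_k=\sup_S\frac{\|\langle X_{t_k}^2\rangle_S\|_*}{t_k}.
\ee

\subsection{1) Effect of one block}

\begin{lemma}\label{lem:block}
For every $\varepsilon>0$, $\ D_k\le C_\varepsilon m_k+\varepsilon(R_k+R_{k+1})$.
\end{lemma}

\begin{proof}
Let $J=[a,b]=S\cap I_k$ and $S_0=S\setminus I_k$. The negative part of $H_S-H_{S_0}+\tau(J)/12$ is $O_*(m_k)$ by \eqref{jensen}. We bound the positive part.

\emph{Step 1: trimming.} Let $\ell=c(t_k)^{-2}=t_k/u_k$. If $|J|\le2\ell$, Lemma \ref{lem:weak} concludes the proof. Otherwise let $J'=[a+\ell,b-\ell]$ and $S'=S_0\cup J'$. Lemma \ref{lem:weak}, used twice, gives $H_S-H_{S'}=O_*(1)$. Also $\tau(J\setminus J')\le4$. So it suffices to treat $S'$. Let $\tilde W(x,y)$ be $W_{I_k}(x,y)$ for the profile $c\mathbf 1_{J'}$.

\emph{Step 2: a bound uniform in the endpoints.} Let $\Delta=|I_k|$, and let $W^+$ be $W_{I_k^+}(0,0)$ for the profile $c\mathbf 1_{J'}$. For $\ell\le r\le\Delta$, the inequality $\frac{z^2}{r+\Delta}\le\frac{(z-x)^2}{r}+\frac{x^2}\Delta$ gives
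\be
p_r(z-x)\le(2\Delta/\ell)^{1/2}\,e^{x^2/4\Delta}\,p_{r+\Delta}(z).
\ee
Apply this to the free propagation on each side of $J'$. Since $\Delta/\ell\le u_k$ and $p_{3\Delta}(0)/p_\Delta(y-x)\le e^{(x^2+y^2)/2\Delta}$, we obtain
\be\label{harnack}
\tilde W(x,y)\le2u_k\,e^{3(x^2+y^2)/4\Delta}\,W^+ .
\ee
Starting from $W^+$, switch on the noise in the two components of $I_k^+\setminus J'$. By \eqref{jensen} and Lemma \ref{lem:short},
\be\label{plus}
\log W^++\frac{\tau(J')}{12}\le\log W_{I_k^+}(0,0)+\frac{\tau(I_k^+)}{12}+O_*(m_k)=O_*(m_k).
\ee
For $n\in\mathbb Z^2$, let $\Gamma_n$ be the supremum of $(\log\tilde W+\tau(J')/12)_+$ over the box $w_kn+[-w_k,w_k]^2$. By \eqref{harnack}, \eqref{plus} and (P2), $\Gamma_n=O_*(m_k)$ for all $n$. Every $(x,y)$ lies in a box with $m_k|n|^2\le(x^2+y^2)/t_k$. So \eqref{max} provides a variable $\Gamma$, with $\|\Gamma\|_*\le C_\varepsilon m_k$, such that
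\be\label{quad}
\log\tilde W(x,y)+\tau(J')/12\le\Gamma+\varepsilon(x^2+y^2)/t_k\qquad\text{for all }x,y .
\ee

\emph{Step 3: conclusion.} By (P4), $e^{H_{S_0}-H_{S'}}=\langle1/\tilde W(X_{t_{k+1}},X_{t_k})\rangle_{S'}$. Jensen's inequality gives
\be
H_{S'}-H_{S_0}\le\langle\log\tilde W(X_{t_{k+1}},X_{t_k})\rangle_{S'} .
\ee
Insert \eqref{quad}, and note that $S'$ is admissible.
\end{proof}

\subsection{2) Wandering of the polymer}

\begin{lemma}\label{lem:wander}
For all $k\ge0$, we have $R_k+D_k\le C\mu_k$ and $\E\langle\max_{I_k}X^2\rangle\le Ct_k\mu_k$.
\end{lemma}

\begin{proof}
For $j\ge1$ let $f_j$ be the piecewise linear hat function supported on $I_j\cup I_{j-1}$, with $f_j(t_j)=1$. Under $\mathsf P$, the functional $\int f_j'\,dX$ has variance $2\int f_j'^2\asymp1/t_j$. Let $g_j$ be this functional normalized to unit variance. It vanishes on affine paths. So Lemma \ref{lem:tilt} applies with $I=I_j\cup I_{j-1}$ and $B=H_{S\setminus I}-\tau(S\cap I)/12$, and gives
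\be\label{gj}
\|\langle g_j^2\rangle_S\|_*\le C(1+D_j+D_{j-1}).
\ee

Let $G(r,s)=\min(r,s)(1-\max(r,s)/t)$. Then $G(t_k,\cdot)=\sum_jG(t_k,t_j)f_j$. Hence, for every continuous path vanishing at $0$ and $t$,
\be
X_{t_k}=\sum_{j\ge1}G(t_k,t_j)\int f_j'\,dX .
\ee
The remainder after $N>k$ terms is at most $C(|X_{t_N}|+|X_{t_{N+1}}|)$, which tends to $0$. Since $G(t_k,t_j)\le\rho^{-|j-k|/2}\sqrt{t_jt_k}$, the Cauchy-Schwarz inequality gives $X_{t_k}^2/t_k\le C\sum_j\rho^{-|j-k|/2}g_j^2$. With \eqref{gj} and Lemma \ref{lem:block}, we arrive at
\be\label{closed}
R_k\le\sum_{j\ge0}\rho^{-|j-k|/2}\big(C_\varepsilon m_j+C\varepsilon R_j\big).
\ee

The number $\Lambda=\sup_kR_k/\mu_k$ is finite. Indeed, $\sup_S\|H_S\|_*<\infty$ by \eqref{neg}, and Lemma \ref{lem:tilt} applies with $I=[0,t]$, $B=0$ and $g$ proportional to $X_{t_k}$. Using $\mu_j\le\rho^{|j-k|/4}\mu_k$ in \eqref{closed}, we find $\Lambda\le C_\varepsilon+C\varepsilon\Lambda$. Taking $\varepsilon$ small gives $\Lambda\le C$.

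Lemma \ref{lem:block} now bounds $D_k$. The last claim follows from the bounds on $R_k$ and $R_{k+1}$, and from Lemma \ref{lem:tilt} with $I=I_k$.
\end{proof}

\subsection{3) Decoupling of time scales}

\begin{lemma}\label{lem:dec}
If $S\subset[0,t_{k+1}]$ and $S'\subset[t_k,t]$ are admissible, then $H_{S\cup S'}-H_S-H_{S'}=O_*(\mu_k)$.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial, so let $k\ge1$. Under $\mathsf P$, the pair $(X_{t_{k+1}},X_{t_k})$ is a centered Gaussian vector with variances $\asymp t_k$ and correlation in $[0,\rho^{-1/2}]$. Its density $\psi$ with respect to the product of its marginals therefore satisfies $|\log\psi(x,y)|\le C(1+(x^2+y^2)/t_k)$.

Let $\nu$ be the law of $X_{t_{k+1}}$ under $\langle\cdot\rangle_S$, and $\nu'$ the law of $X_{t_k}$ under $\langle\cdot\rangle_{S'}$. By the Markov property, $e^{H_{S\cup S'}-H_S-H_{S'}}=\int\psi\,d\nu\,d\nu'$. Moreover, the law of the pair under $\langle\cdot\rangle_{S\cup S'}$ is proportional to $\psi\,d\nu\,d\nu'$. Jensen's inequality, used in both directions, gives
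\be
\int\log\psi\,d\nu\,d\nu'\ \le\ H_{S\cup S'}-H_S-H_{S'}\ \le\ \langle\log\psi(X_{t_{k+1}},X_{t_k})\rangle_{S\cup S'} .
\ee
Both bounds are $O_*(1+R_k+R_{k+1})$, and Lemma \ref{lem:wander} concludes the proof.
\end{proof}

\subsection{4) A favorable event}

Call $k$ \emph{dominant} if $u_j\le\rho^{|j-k|/4}u_k$ for all $j\ge0$. For such $k$ we have $\mu_k\le Cm_k$. Any maximizer of $u_k$ is dominant.

More generally, fix $j$ and let $k$ maximize $\rho^{-|j-k|/4}u_k$. Then $k$ is dominant by the triangle inequality, and $v_j\le\rho^{-|j-k|/8}v_k$. Summing over $j$, we get
\be\label{dominant}
v(t)\le C\sum_{k\text{ dominant}}v_k .
\ee

\begin{lemma}\label{lem:event}
Let $p_0=(1-F_{\rm GUE}(3))/2>0$. There exist $n_0$ and $(U_n)_{n\ge n_0}$, depending only on $K$, with the following property. Let $n\ge n_0$, and let $k$ be dominant with $u_k\ge U_n$. Let $J$ be the middle third of $I_k$, let $Q=[w_k,3w_k]\times J$, and let $\mathcal G$ be generated by the noise in $Q$. Then there is an event $\mathcal E\in\mathcal G$ with $\PP(\mathcal E)\ge p_0^n/2$ on which
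\be\label{event}
\E[H\mid\mathcal G]-\E H\ge n^{2/3}m_k/C,\qquad\E\big[\langle\mathbf 1_{X\text{ meets }Q}\rangle\,\big|\,\mathcal G\big]\ge1/4 .
\ee
The constant $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
\emph{Step 1: the event.} Divide $J$ into $n$ equal intervals $J_i=[s_{i-1},s_i]$, and put $\tau_i=\tau(J_i)\asymp u_k/n$. We may assume $m_k\ge4$. For $z=(z_0,\dots,z_n)$ in the cube $\mathcal B=[2w_k,2w_k+\sqrt{t_k}\,]^{n+1}$, let $W_i(z)$ be the part of $W_{J_i}(z_{i-1},z_i)$ carried by the paths which stay within $w_k/2$ of their chord. By (P1), these $n$ variables are $\mathcal G$-measurable and independent.

By Lemmas \ref{lem:tilt} and \ref{lem:short} and Markov's inequality,
\be
\PP\big(W_i(z)<\tfrac12W_{J_i}(z_{i-1},z_i)\big)\le C|J_i|m_k/w_k^2\le C/n .
\ee
On $J_i$ the error in Lemma \ref{lem:short} is $O_*(n^{-2}(1+\tau_i^{1/3}))$. So, by the TW limit in \eqref{input}, we can choose $n_0$ and then $U_n$ such that
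\be
\PP\big(\log W_i(z)+\tau_i/12\ge\tau_i^{1/3}\big)\ge p_0\qquad\text{for all }i\text{ and }z .
\ee
Let $\mathcal A$ be the set of $z\in\mathcal B$ for which these $n$ events all occur. Its mean volume is at least $p_0^n|\mathcal B|$. Hence $\mathcal E=\{|\mathcal A|\ge p_0^n|\mathcal B|/2\}$ has probability at least $p_0^n/2$.

\emph{Step 2: the gain in free energy.} Consider the bridge on $I_k$ from $x$ to $y$. The density of $(X_{s_0},\dots,X_{s_n})$ on $\mathcal B$ is at least
\be
|\mathcal B|^{-1}\exp\big(-C_n-Cm_k-C(x^2+y^2)/t_k\big).
\ee
Only $C_n$ depends on $n$, and we enlarge $U_n$ so that $C_n+\log(2/p_0^n)\le m_k$. Let $J_-$ and $J_+$ be the outer thirds of $I_k$. Write $W_{I_k}(x,y)$ as an integral over $z$, restrict it to $\mathcal A$, and apply Jensen's inequality for the uniform law on $\mathcal A$. On $\mathcal E$ this gives
\be
\log W_{I_k}(x,y)\ge\sum_i\tau_i^{1/3}-\frac{\tau(J)}{12}-Cm_k-C\,\frac{x^2+y^2}{t_k}+\frac1{|\mathcal A|}\int_{\mathcal A}\log\big(W_{J_-}(x,z_0)W_{J_+}(z_n,y)\big)dz .
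\ee
Now use $H-H^{(k)}\ge\int\log W_{I_k}d\pi$, with $\pi$ as in (P4). The measure $\pi$, the fields $W_{J_\pm}$ and $\mathcal G$ are independent. By Lemmas \ref{lem:short} and \ref{lem:wander} and the bound $\mu_k\le Cm_k$, on $\mathcal E$ we have
\be\label{gain}
H-H^{(k)}+\tau(I_k)/12\ge n^{2/3}m_k/C-\Xi,\qquad\Xi\ge0,\qquad\E[\Xi\mid\mathcal G]\le Cm_k .
\ee
The left side has mean at most $CD_k\le Cm_k$, and $H^{(k)}$ is independent of $\mathcal G$. This proves the first claim, once $n_0$ is large enough.

\emph{Step 3: the polymer visits $Q$.} Let $H'\le H$ be the logarithm of the weight of the paths which avoid $Q$. By (P1), $H'-H^{(k)}+\tau(I_k)/12$ is independent of $\mathcal G$. Its positive part has mean at most $CD_k$. Together with \eqref{gain} and Markov's inequality, this shows that on $\mathcal E$ we have $H-H'\ge\log2$ with conditional probability at least $1/2$, provided $n_0$ is large. The second claim follows.
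\end{proof}

\section{IV Asymptotic analysis}

\subsection{1) Mean, variance and wandering: proof of Theorem \ref{thm:var}}

{\bf Upper bound.} Put $b_k=u_k^{1/4}$ if $u_k\le1$, and $b_k=\mu_k$ otherwise. Since $m_j\le2+u_j^{1/3}\mathbf 1_{u_j>1}$, Young's convolution inequality gives
\be\label{young}
\sum_{k:\,u_k>1}\mu_k^r\le C\sum_{k:\,u_k>1}u_k^{r/3},\qquad r=1,2 .
\ee
In particular $\sum_kb_k^2\asymp v(t)$.

Let $S$ be a union of blocks, and reveal the noise in these blocks one at a time. The martingale increment of $H_S$ due to $I_k$ is unchanged if we subtract $H_{S\setminus I_k}$ and a constant from $H_S$. By Lemmas \ref{lem:weak} and \ref{lem:wander}, its $L^p$ norm is at most $C_pb_k$. Burkholder's inequality gives
\be\label{burk}
\|H_S-\E H_S\|_p^2\le C_p\sum_{k:\,I_k\subset S}b_k^2 .
\ee
The choice $S=[0,t]$ proves the upper bounds in \eqref{var}.

\medskip
{\bf Mean.} By Lemma \ref{lem:weak}, $\E H_{[0,t_N]}\to0$ as $N\to\infty$. Switch on the other blocks one at a time. The block $I_k$ changes the mean by $-\tau(I_k)/12$, up to an error. This error is at most $Cu_k^{1/2}$ if $u_k\le1$, since $\Phi(\pi)$ is centered, and at most $C\mu_k$ otherwise. Then \eqref{young} gives \eqref{mean}.

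\medskip
{\bf Lower bound.} Let $\mathcal F_k$ be generated by the noise during $I_k$. These $\sigma$-fields are independent, so
\be\label{hoeff}
\Var H\ge\sum_k\Var\E[H\mid\mathcal F_k].
\ee
By \eqref{dominant}, it suffices to prove that $\Var\E[H\mid\mathcal F_k]\ge v_k/C$ for dominant $k$. Let $U=U_{n_0}$. If $u_k\ge U$, this follows from Lemma \ref{lem:event} with $n=n_0$, because $\mathcal G\subset\mathcal F_k$.

Suppose that $u_k<U$. Let $\varphi$ be the indicator function of $[-C_1w_k,C_1w_k]\times I_k$. By Lemma \ref{lem:wander}, we can fix $C_1=C_1(K)$ such that $\E\langle\varphi(X_s,s)\rangle\ge1/2$ for $s\in I_k$. Replacing $\xi$ by $\xi+\varepsilon\varphi$ adds $\log\big\langle\exp\big(\varepsilon\int\sqrt{2c(s)}\,\varphi(X_s,s)ds\big)\big\rangle$ to $H$. Differentiating the Cameron-Martin formula at $\varepsilon=0$, we find
\be
\E[H\,\xi(\varphi)]=\int_{I_k}\sqrt{2c(s)}\;\E\langle\varphi(X_s,s)\rangle\,ds\ge t_k\sqrt{c(t_k)}/C .
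\ee
The variable $\xi(\varphi)$ is centered and $\mathcal F_k$-measurable, with variance at most $Ct_kw_k$. By the Cauchy-Schwarz inequality,
\be
\Var\E[H\mid\mathcal F_k]\ge\frac{t_kc(t_k)}{Cw_k}=\frac{u_k^{1/2}}{Cm_k^{1/2}} .
\ee
Since $u_k<U$, this is at least $v_k/C$.

\medskip
{\bf Wandering.} By Lemma \ref{lem:wander}, $\E\langle\max X^2\rangle\le C\sum_kt_k\mu_k\le CtM(t)$. If $u(t)=\max_{s\le t}u(s)\ge U$, then $k=0$ is dominant. The second part of \eqref{event} then gives $\E\langle\max X^2\rangle\ge w_0^2\,p_0^{n_0}/8$, and $w_0^2=tM(t)$. \qed

\subsection{2) Saturation: proof of Theorem \ref{thm:phases}(a)}

Let $e(s)=\int_s^\infty c(r)r^{-1/2}dr=\int_s^\infty u^{1/2}dr/r$, and suppose first that it is finite. Then $u(s)^{1/2}\le Ce(s)\to0$. Consequently $v(\infty)$ and $\tau(\infty)$ are finite.

Take $s$ large and $t>s$. Starting from $S=[0,s]$, switch on the intervals $I_k\cap[s,t]$ in increasing order of time, and apply Lemma \ref{lem:weak} at each step. The terms $\Phi(\pi)$ are martingale increments, hence orthogonal. Therefore
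\be\label{cauchy}
\|H-H_{[0,s]}\|_2\le C\big(e(s)^{1/2}+e(s)\big),\qquad\text{uniformly in }t .
\ee
For fixed $s$, dominated convergence gives, almost surely,
\be
e^{H_{[0,s]}}=\int Z(x,s)\frac{p_{t-s}(x)}{p_t(0)}\,dx\ \xrightarrow[t\to\infty]{}\ N_s:=\int Z(x,s)\,dx .
\ee
The positive martingale $N_s$ has an almost sure limit $N_\infty$. By \eqref{cauchy}, $H$ is Cauchy in probability as $t\to\infty$, and its limit is also the limit of $\log N_s$. So $\log N_\infty$ is finite and $H\to\log N_\infty$. By Theorem \ref{thm:var}, $H$ is bounded in every $L^p$. The convergence thus holds in every $L^p$, and the limit has variance $\asymp v(\infty)>0$.

If $e(s)=\infty$, then $v(t)\to\infty$. Let $\tilde H$ be an independent copy of $H$. By \eqref{var} and the Paley-Zygmund inequality, $\PP(|H-\tilde H|\ge\sqrt{v(t)}/C)\ge1/C$. This excludes tightness under any deterministic centering. \qed

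\subsection{3) Gaussian phase: proof of Theorem \ref{thm:phases}(b) and (c)}

We abbreviate $v=v(t)$ and $M=M(t)$.

\medskip
{\bf Cutting.} Choose at most $N$ blocks, called cuts. They separate the other blocks into at most $N+1$ runs $S_i$ of consecutive blocks. The variables $H_{S_i}$ are independent. We claim that
\be\label{cut}
\Big\|H-\E H-\sum_i(H_{S_i}-\E H_{S_i})\Big\|_2\le CM\sqrt N .
\ee

Let $S$ be a union of consecutive blocks, and split it at a cut as $S=S'\cup I_k\cup S''$. By Lemmas \ref{lem:wander} and \ref{lem:dec}, the error $H_S-H_{S'}-H_{S''}$ has standard deviation at most $CM$. It depends only on the noise during $S$. Split $[0,t]$ at its median cut, then split each part at its median cut, and so on. At stage $j=0,1,\dots,\lfloor\log_2N\rfloor$ there are at most $2^j$ errors, and they are independent. Their sum has standard deviation at most $C2^{j/2}M$. Summing over $j$ proves \eqref{cut}.

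\medskip
{\bf Proof of (b).} Let $\varepsilon=M/\sqrt v$. Since $d_W(\chi_t,\mathcal N)\le2$, we may assume that $\varepsilon$ is small. Let $N=\lceil1/\varepsilon\rceil$. Declare $I_k$ a cut if the interval $(\sum_{j<k}b_j^2,\sum_{j\le k}b_j^2]$ contains a multiple of $N^{-1}\sum_jb_j^2$. There are at most $N$ cuts, and the sum of $b_k^2$ over each run is at most $Cv/N$.

Let $T=\sum_i(H_{S_i}-\E H_{S_i})$. By \eqref{cut}, $\|H-\E H-T\|_2\le C\sqrt{\varepsilon v}$. By \eqref{var}, it follows that $\Var T\asymp v$, and that $\chi_t$ is within $C\sqrt\varepsilon$ of $T/\|T\|_2$ in $L^2$. The Berry-Esseen inequality in Wasserstein distance for independent summands \cite{Gold}, together with \eqref{burk}, gives
\be
d_W\Big(\frac T{\|T\|_2},\mathcal N\Big)\le\frac{\sum_i\|H_{S_i}-\E H_{S_i}\|_3^3}{\|T\|_2^3}\le\frac{CN(v/N)^{3/2}}{v^{3/2}}\le C\sqrt\varepsilon .
\ee
This proves \eqref{BE}.

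\medskip
{\bf Proof of (c).} Sufficiency follows from (b). For necessity, suppose that $v\to\infty$ and $M^2\ge\varepsilon^2v$ along a subsequence, for some $\varepsilon>0$. Let $k$ maximize $u_k$. Then $k$ is dominant, $m_k\ge M/C$, and $u_k\to\infty$. For each fixed $n\ge n_0$, Lemma \ref{lem:event} eventually applies, and gives
\be
\|\chi_t\|_n\ge\frac{\|\E[H\mid\mathcal G]-\E H\|_n}{C\sqrt v}\ge\Big(\frac{p_0^n}2\Big)^{1/n}\frac{n^{2/3}m_k}{C\sqrt v}\ge\frac{\varepsilon\,n^{2/3}}{C}.
\ee
By \eqref{var}, each moment of $\chi_t$ is bounded. Convergence in law to $\mathcal N$ would therefore imply $\|\chi_t\|_n\to\|\mathcal N\|_n\le\sqrt n$. This is a contradiction for large $n$. \qed

\subsection{4) Amplitude of the variance: proof of Theorem \ref{thm:amp}}

Here $M(t)$ is bounded, and constants may depend on this bound.

\medskip
{\bf Case $\lambda=0$.} Let $\pi_k$ be the polymer law of $(X_{t_{k+1}},X_{t_k})$ when the noise in $I_k$ is switched off. Let $\pi_k^0$ be the law of this pair under $\mathsf P$. We first show that
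\be\label{tv}
\E\|\pi_k-\pi_k^0\|_{\rm TV}\to0\qquad\text{as }k\to\infty\text{ and }t_k\to\infty .
\ee

Fix $L$, and switch off the blocks $I_j$ with $0<|j-k|\le L$ one at a time. By (P4), each step changes the law of the pair by at most $2\int|W_{I_j}-1|\,d\pi$ in total variation. By Lemma \ref{lem:weak}, this has mean at most $Cu_j^{1/4}$, which tends to $0$.

After these steps, the path is a free bridge between the times $t_{k+L+1}$ and $t_{k-L}$. By Lemma \ref{lem:wander}, its endpoints have mean squares at most $Ct_{k+L+1}$ and $Ct_{k-L}$. Given the endpoints, $(X_{t_{k+1}},X_{t_k})/\sqrt{t_k}$ is Gaussian, with a mean of size $O(\rho^{-L/2})$ in $L^2$. As $L\to\infty$, its covariance tends to that of the free motion at times $(1/\rho,1)$. The same holds under $\mathsf P$. Letting $L\to\infty$ proves \eqref{tv}.

Lemma \ref{lem:weak} and \eqref{tv} give, in the same limit,
\be\label{lin}
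\|H-H^{(k)}-\Phi(\pi_k^0)\|_2=o(u_k^{1/4}).
\ee
We compare the lower bound \eqref{hoeff} with the Efron-Stein inequality $\Var H\le\sum_k\E\Var(H\mid\mathcal F_j,\,j\ne k)$. By \eqref{lin}, the $k$-th term of each sum equals $\Var\Phi(\pi_k^0)+o(u_k^{1/2})$. For fixed $k_0$ and $s_0$, the blocks with $k\le k_0$ or $t_k\le s_0$ contribute $O(1)$. Since $v(t)\to\infty$, we conclude that $\Var H\simeq\sum_k\Var\Phi(\pi^0_k)$.

Under $\mathsf P$, the variable $X_s$ has density $p_{s(1-s/t)}$. Hence, using that $u$ is bounded,
\be
\sum_k\Var\Phi(\pi_k^0)=\int_0^t2c(s)\,p_{2s(1-s/t)}(0)\,ds=\frac1{\sqrt{2\pi}}\int_0^t\frac{c(s)\,ds}{\sqrt{s(1-s/t)}}=\frac1{\sqrt{2\pi}}\int_0^t\frac{c(s)\,ds}{\sqrt s}+O(1).
\ee

\medskip
{\bf Case $\lambda>0$.} There are $n\simeq\log t/\log\rho$ blocks with $t_k\ge1$. Fix $L$, and take as cuts those among them whose index is a multiple of $L+1$. The earliest run has bounded variance by \eqref{burk}. Every other nonempty run has the form $S=[\rho^{-L}s,s]$.

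Rescale time by $s$ and space by $\sqrt s$. Then $e^{H_S}$ becomes the partition function of a bridge on $[0,t/s]$, with noise variance $\sqrt{u(sr)/r}$ at times $r\in[\rho^{-L},1]$. Let $s\to\infty$ and $t/s\to\infty$. The noise variance tends uniformly to $\sqrt{\lambda/r}$. The density of the bridge on $[0,1]$ with respect to the free motion stays bounded and tends to $1$. So the series \eqref{chaos} converges in $L^2$. By \eqref{neg}, $\Var H_S$ tends to a limit $V_L$ which depends only on $L$, $\rho$ and $\lambda$.

The variances of the runs are bounded for fixed $L$, so $\sum_i\Var H_{S_i}=nV_L/(L+1)+o(n)$. By \eqref{cut},
\be
\limsup_{t\to\infty}\Big|\sqrt{\Var H/n}-\sqrt{V_L/(L+1)}\Big|\le C/\sqrt L .
\ee
Letting $L\to\infty$ shows that $\Var H/\log t$ converges. Any two profiles lie in a common class $\mathcal C_K$ and can be treated with the same $\rho$. So the limit $\sigma^2(\lambda)$ depends only on $\lambda$.

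Finally, the profile $c=(1+t/\lambda)^{-1/2}$ belongs to $\mathcal C_2$, satisfies $u\to\lambda$, and has $v(t)\simeq(\lambda^{1/2}+\lambda^{2/3})\log t$. Theorem \ref{thm:var} with $K=2$ gives the stated bounds on $\sigma^2(\lambda)$. \qed

\end{document}
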